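# Large Bids as Lotteries: A 0.53-Competitive Algorithm for AdWords with General Bids

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the AdWords problem, queries arrive online and are assigned to advertisers with limited budgets. The optimal competitive ratio is $1-1/e$ when bids are small relative to budgets. For arbitrary bids, the best guarantee we know of is $0.504$, barely above that of the greedy rule. We give a randomized algorithm with ratio $0.53$, even against the linear programming relaxation. It values a risky opportunity by combining its payoff with its chance of success. Advertisers occasionally claim priority on a query, and every claim is a lottery calibrated to the same expected payoff. One counter per advertiser can then space out claims on bids of different sizes. The proof is elementary and self-contained. The optimal ratio remains open.

**JEL Classification:** C61, C78, D44

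**Keywords:** AdWords, Online Matching, Correlated Selection, Competitive Analysis.

## 1 Introduction

Search platforms must assign each query to an advertiser before later queries are known, and no advertiser pays more than its budget. Mehta, Saberi, Vazirani and Vazirani (2007) formalized this as the AdWords problem and obtained the optimal competitive ratio $1-1/e$ for small bids. The case in which a single bid can consume much of a budget has been open since then. This paper raises the guarantee for that case to $0.53$.

Progress on general bids has been slow. The greedy rule earns half of the optimum, and no deterministic algorithm does better (Karp, Vazirani and Vazirani, 1990). Huang, Zhang and Zhang (2020) first passed $1/2$, with a ratio of $0.5016$. Chen, Huang and Sun (2024) reached $0.504$, which to our knowledge is the best earlier result. In the other direction, Panigrahi and Zhang (2026) show that $1-1/e$ is unattainable. Huang, Tang and Wajc (2024) list the optimal ratio as an important open problem.

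Our approach has a parallel in the economics of job recommendation. Bied et al. (2026) treat a vacancy as a lottery and show that neither its payoff nor its probability of success is enough to rank it. The right index combines the two into an expected surplus, and choice probabilities alone do not reveal it. Their model has no budgets or competition, and they do not study worst-case guarantees.

We also combine payoff and probability, in lotteries that the algorithm creates. Each query is first divided into fractional shares. It is then awarded through a race that each advertiser wins with probability exactly equal to its share. An advertiser may *claim* a query, which improves its chance in that race at the expense of its chances in others. We calibrate every claim so that

$$\text{(increase in the probability of winning)}\times\text{(bid as a fraction of the budget)}=\tfrac25 .$$

Claims on different bids thereby become interchangeable, and only their number matters. That number can be kept within one of its mean at all times. Choice probabilities are unchanged, but our bound on the unspent budget improves. The margin over $1/2$ grows from $0.004$ to $0.03$.

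Our analysis belongs to the literature on online correlated selection begun by Fahrbach et al. (2020), and several ingredients are borrowed. The fractional stage is the primal-dual water-filling of Buchbinder, Jain and Naor (2007). We combine it with a rounding guarantee as in Gao et al. (2021) and Chen, Huang and Sun (2024). Feeding private, negatively correlated signals into a contest is an idea of Blanc and Charikar (2021), who use it for edge-weighted matching. Correlating large bids while exploiting the additivity of smaller ones goes back to the two earlier papers on general bids. The counter is the online version, due to Naor, Srinivasan and Wajc (2025), of pivotal sampling (Deville and Tillé, 1998; Srinivasan, 2001). Our comparison with independent variables follows the method of Shao (2000).

Our contribution is the calibration of claims, a race that implements it exactly, and the resulting bound. In the related model of stochastic rewards, where Udwani (2026) recently passed $1/2$ for arbitrary probabilities, the lotteries are instead part of the input.

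Section 2 sets out the model and the algorithm, Section 3 establishes its performance, and Section 4 concludes. All proofs are in Appendix A.

## 2 AdWords model with randomized claims

**Overview.** The algorithm handles each query in three steps. It (i) computes deterministic shares, (ii) decides which advertisers make a claim, and (iii) draws one random clock per advertiser and awards the query to the earliest.

### 2.1 Environment and primitives

**Advertisers and queries.** There are finitely many advertisers $i$, with known budgets $B_i>0$. Queries $j=1,\dots,n$ arrive in order. Query $j$ reveals bids $b_{ij}\ge0$ and is irrevocably assigned to at most one advertiser. The input is arbitrary but fixed before the algorithm draws its randomness.

**Payoffs.** An advertiser pays the smaller of its budget and the sum of its assigned bids. Truncating bids at the budget changes no payment, so we assume $p_{ij}:=b_{ij}/B_i\le1$. The unspent fraction of a budget and the total revenue are

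$$r_i=\Big(1-\sum_{j\text{ assigned to }i}p_{ij}\Big)^+,\qquad \mathrm{ALG}=\sum_iB_i(1-r_i).$$

We discard queries with no positive bid.

**Benchmark.** We compare revenue with

$$\mathrm{LP}=\max\Big\{\sum_{i,j}b_{ij}z_{ij}:\ z\ge0,\ \ \sum_iz_{ij}\le1\ \ \forall j,\ \ \sum_jp_{ij}z_{ij}\le1\ \ \forall i\Big\}.$$

Any assignment gives a feasible point of equal value once the variables of over-budget advertisers are scaled down. Hence $\mathrm{LP}$ is at least the offline optimum.

### 2.2 Shares: ranking by expected surplus

For $0\le\kappa\le0.22$ and $t\ge0$, define

$$h(\kappa)=\tfrac{\kappa}{4}-\ln\big[(1+\tfrac54\kappa)(1-\kappa)\big],\qquad g(t)=\max_{0\le\kappa\le0.22}\{\kappa t-h(\kappa)\},\qquad f(t)=e^{-t-g(t)},$$

and

$$H(t)=\int_0^\infty e^{-s}f(t+s)\,ds,\qquad R(t)=f(t)-H(t),\qquad \Gamma=R(0).$$

**Proposition 2.1 (The index).** *We have $f(0)=1$ and $H'=-R$. The function $R$ is positive and continuous, and $e^{4t/5}R(t)$ is nonincreasing. Moreover, $\Gamma>0.53$.*

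*Proof.* In Appendix A.

Each advertiser has a *level* $t_i$, initially zero. Let

$$\ell(\tau)=\tfrac54\ln(1+\tfrac45\tau).$$

When query $j$ arrives, the algorithm chooses shares $x_{ij}\ge0$ that sum to one over the positive bidders. It chooses them so that every advertiser with a positive share maximizes

$$b_{ij}\,R\big(t_i+\ell(x_{ij}p_{ij})\big).\tag{1}$$

Such shares exist, because this is the first-order condition for maximizing the concave function $\sum_i\int_0^{x_{ij}}b_{ij}R(t_i+\ell(zp_{ij}))\,dz$ over the simplex. We call $\tau_{ij}=x_{ij}p_{ij}$ the *planned load*, and we raise $t_i$ by $\ell(\tau_{ij})$. Shares and levels depend only on the input.

**Interpretation.** The function $f(t)$ will bound the expected unspent fraction at level $t$. A marginal unit of bid is credited with revenue $-f'(t)$, and it raises the advertiser's reservation value $\Gamma-R(t)$ by $-R'(t)$. The difference is $R(t)$, so (1) ranks advertisers by expected surplus.

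### 2.3 Claims: lotteries of equal value

Fix an advertiser and suppress its index. Set

$$\mu=\tfrac25,\qquad m(\theta)=\frac{-\ln(1-\theta)}{\theta}.$$

The function $m$, which also appears in the logit surplus formula of Bied et al. (2026), increases from $1$ to $\infty$ on $(0,1)$.

Call query $j$ *heavy* for this advertiser if $\tau_j>1/4$, and *light* otherwise. If $j$ is light and $p_j-\tau_j>\mu$, let $\theta_j\in(0,1)$ solve

$$m(\theta_j)=\frac{p_j-\tau_j}{\mu}.\tag{2}$$

In every other case let $\theta_j=0$. The *claim probability* is $c_j=\tau_j\theta_j/\mu$, which is at most $5/8$.

Claims $C_j\in\{0,1\}$ are drawn by a counter. Write $s_j=\sum_{l\le j}c_l$ and $N_j=\sum_{l\le j}C_l$. Let $\rho_j=s_j-\lfloor s_j\rfloor$ and $Z_j=N_j-\lfloor s_j\rfloor$, with $\rho_0=Z_0=0$. Given the past, $C_j=1$ with the following probability:

| | $Z_{j-1}=0$ | $Z_{j-1}=1$ |
|---|---|---|
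| $\rho_{j-1}+c_j<1$ | $c_j/(1-\rho_{j-1})$ | $0$ |
| $\rho_{j-1}+c_j\ge1$ | $1$ | $(\rho_{j-1}+c_j-1)/\rho_{j-1}$ |

**Proposition 2.2 (The counter).** *For every $j$:*

1. *$\mathbb P(C_j=1)=c_j$.*
2. *$Z_j\in\{0,1\}$ and $\mathbb P(Z_j=1)=\rho_j$.*
3. *$\operatorname{Cov}\big(F(C_1,\dots,C_{j-1}),\,C_j\big)\le0$ for every nondecreasing $F$.*

*Proof.* In Appendix A.

### 2.4 Clocks: a race that preserves the shares

The advertiser now draws a clock $\xi_j$. We drop the index $j$. If $x=0$, the clock is infinite. If $x>0$ and $\theta=0$, it is exponential with rate $x$.

In the remaining case $0<x<1$. Put $T=-\ln(1-\theta)/(1-x)$, so that $xT=c$ by (2). The clock has density $d_C$, where

$$d_0(s)=xe^{-x(s-T)}\mathbf 1\{s>T\},\qquad d_1(s)=\frac{xe^{-xs}-(1-c)\,d_0(s)}{c}.\tag{3}$$

The function $d_1$ integrates to one, and it is nonnegative because $(1-c)e^c\le1$.

An advertiser's clocks are independent given its claims. Different advertisers use independent randomness. **The query is assigned to the advertiser with the smallest clock.**

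**Proposition 2.3 (Rivals can be treated as independent).** *Advertiser $i$ receives query $j$ with probability $x_{ij}$. Moreover, suppressing $i$ and omitting queries with $x_j=0$,*

$$\mathbb E[r]\le\mathbb E\Big(1-\sum_jp_jW_j\Big)^+,$$

*where the $W_j\in\{0,1\}$ are independent given the advertiser's own claims $C$, and*

$$\mathbb P(W_j=1\mid C)=x_j(1-\theta_j)+C_j\,\frac{\mu}{p_j}.\tag{4}$$

*Proof.* In Appendix A.

**Interpretation.** Equation (4) is the calibration described in the introduction. A claim adds $\mu/p_j$ to the chance of winning a bid of size $p_j$. The claims of rivals create dependence across queries, but this dependence can only help.

## 3 Performance of the algorithm

### 3.1 Decomposing the unspent budget

For a fixed advertiser, define

$$M=\sum_{j\text{ light}}\tau_j(1-\theta_j),\qquad D=\sum_{j\text{ light}}x_j(1-\theta_j)\min\{p_j,1-p_j\}.$$

**Proposition 3.1 (Decomposition).**

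$$\mathbb E[r]\le\prod_{j\text{ heavy}}(1-\tau_j)\ \times\ \mathbb E\big[(1-\mu)^{N_n}\big]\ \times\ e^{-M}\ \times\ (1+D)e^{-D}.\tag{5}$$

*Proof.* In Appendix A.

The four factors account for (i) heavy queries, (ii) claims, (iii) the load won without claiming, and (iv) the fact that bids below the full budget can be combined. The second factor drives the improvement for large bids, and the fourth does so for small ones. The next result shows that no mixture of sizes escapes both.

**Proposition 3.2 (Unspent budget).** *Every advertiser satisfies $\mathbb E[r_i]\le f(t_i)$, where $t_i=\sum_j\ell(\tau_{ij})$ is its final level.*

*Proof.* In Appendix A.

### 3.2 The competitive ratio

**Proposition 3.3 (Main result).** *On every AdWords instance, with no restriction on bids,*

$$\mathbb E[\mathrm{ALG}]\ \ge\ \Gamma\cdot\mathrm{LP}\ \ge\ 0.53\cdot\mathrm{LP}.$$

*In particular, the algorithm is $0.53$-competitive against the offline optimum.*

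*Proof.* In Appendix A.

### 3.3 Implications for the design of rounding rules

The following remarks explain the construction. They are not used in the proofs.

**Why correct choice probabilities are not enough.** Suppose that clocks were independent across queries, bids equalled budgets, and shares were tiny. The expected unspent fraction would then approach $e^{-t}$. Our formula for the ratio would give $1-\int_0^\infty e^{-2t}dt=1/2$. The race with claims has the same choice probabilities, so its advantage comes entirely from correlation across queries.

**Why claims are not calibrated by winning probability alone.** If all claims raised the chance of winning equally, claims on smaller bids would advance the counter while delivering less. Equalizing the product of probability and payoff gives every claim the same factor $1-\mu$ in (5). Controlling the number of claims then suffices.

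**Why levels are concave in the planned load.** An advertiser with a large share has few rivals, so a claim changes its prospects less. Water-filling has slack on exactly these queries. The increment $\ell(\tau)\le\tau$ passes that slack to the rounding step.

## 4 Conclusion

We have shown that AdWords with general bids admits a $0.53$-competitive algorithm. The main device is to value each randomized claim by its probability of success times its payoff, and to hold that value constant across bids.

The result narrows the gap below $1-1/e$ but does not close it, and we do not claim that $0.53$ is optimal. Two sources of loss are visible. The counter does not react to whether a claim actually wins, and small bids are not coordinated with large ones. Reducing either loss is a natural next step.

## Appendix A: Proof of propositions

### Proof of Proposition 2.1

Put $w=\kappa/4-5\kappa^2/4$. Then $h(\kappa)=\frac54\kappa^2+w-\ln(1+w)$, and $|w|\le1/80$ for $\kappa\in[0,0.22]$. Since $0\le w-\ln(1+w)\le w^2/(1+w)$,

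$$\tfrac54\kappa^2\le h(\kappa)\le\tfrac54\kappa^2+0.00016.\tag{A1}$$

As $h(0)=0$, this gives $g(0)=0$ and $f(0)=1$.

The function $g$ is convex with slopes in $[0,0.22]$, so $e^{-1.22s}\le f(t+s)/f(t)\le e^{-s}$ for $s\ge0$. Hence $f/2.22\le H\le f/2$, and therefore $f/2\le R\le\frac59f$.

Differentiating $H(t)=e^t\int_t^\infty e^{-z}f(z)\,dz$ gives $H'=H-f=-R$. The function $R$ is locally Lipschitz, and almost everywhere

$$R'=f'+R\le-f+R\le-\tfrac45R .$$

Thus $e^{4t/5}R(t)$ is nonincreasing.

It remains to bound $\Gamma=1-H(0)$. Take $\kappa=\min\{2t/5,\,0.22\}$ in the definition of $g$ and use (A1):

$$g(t)+0.00016\ \ge\ \begin{cases}t^2/5,&t\le0.55,\\ 0.22\,t-0.0605,&t\ge0.55.\end{cases}$$

Since $e^{-z}\le1-z+z^2/2$ for $z\ge0$,

$$H(0)\le e^{0.00016}\Big[I_0-\frac{I_2}{5}+\frac{I_4}{50}+\frac{e^{-1.1605}}{2.22}\Big],$$

where

$$I_k=\int_0^{0.55}t^ke^{-2t}dt=\frac{k!}{2^{k+1}}\Big(1-e^{-1.1}\sum_{l=0}^k\frac{1.1^l}{l!}\Big).$$

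Evaluation gives $I_0<0.333565$, $I_2/5>0.004979$, $I_4/50<0.000082$ and $e^{-1.1605}/2.22<0.141140$. The bracket is below $0.469808$, so $H(0)<0.4699$ and $\Gamma>0.5301$. ∎

### Proof of Proposition 2.2

**Points 1 and 2.** We use induction, writing $\rho=\rho_{j-1}$ and $c=c_j$.

If $\rho+c<1$, then $\mathbb P(C_j=1)=c$ and $Z_j=Z_{j-1}+C_j$. The pair $(Z_{j-1},C_j)=(1,1)$ cannot occur, so $Z_j\in\{0,1\}$.

If $\rho+c\ge1$, then $\mathbb P(C_j=1)=(1-\rho)+(\rho+c-1)=c$ and $Z_j=Z_{j-1}+C_j-1$. The pair $(0,0)$ cannot occur, so again $Z_j\in\{0,1\}$.

In both cases $\mathbb E[Z_j]=\rho_j$.

**Point 3.** Let $\mathcal L_j^z$ be the law of $(C_1,\dots,C_j)$ given $Z_j=z$. We show by induction that $\mathcal L_j^1$ stochastically dominates $\mathcal L_j^0$ whenever both are defined.

Given $Z_{j-1}$, the claim $C_j$ is independent of earlier claims. The law of $(C_1,\dots,C_j)$ given $(Z_{j-1},C_j)=(z,\epsilon)$ is therefore $\mathcal L_{j-1}^z\otimes\delta_\epsilon$. By the induction hypothesis, this law is stochastically nondecreasing in $(z,\epsilon)$.

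In the first case above, $Z_j=0$ corresponds to the pair $(0,0)$, and $Z_j=1$ to a mixture of $(0,1)$ and $(1,0)$. In the second, $Z_j=0$ corresponds to such a mixture, and $Z_j=1$ to $(1,1)$. Dominance follows in both cases.

Consequently $\mathbb E[F\mid Z_{j-1}]$ is nondecreasing in $Z_{j-1}$. By the table, $\mathbb E[C_j\mid Z_{j-1}]$ is nonincreasing. Conditional independence then gives

$$\operatorname{Cov}(F,C_j)=\operatorname{Cov}\big(\mathbb E[F\mid Z_{j-1}],\,\mathbb E[C_j\mid Z_{j-1}]\big)\le0 .\qquad∎$$

### Proof of Proposition 2.3

By (3) and Proposition 2.2, the clock $\xi_{ij}$ is unconditionally exponential with rate $x_{ij}$. The clocks for a single query are independent and their rates sum to one. Hence $i$ wins with probability $x_{ij}$.

**Step 1. Replacing one rival.** Fix $i$ and a rival $k$, and condition on the claims and clocks of all advertisers other than $k$. Almost surely, the load of $i$ is $\sum_jw_jY_j$, where $Y_j=\mathbf 1\{\xi_{kj}>\xi_{ij}\}$. The weight $w_j$ equals $p_{ij}$ if $i$'s clock is finite and precedes those of all rivals other than $k$, and it equals zero otherwise.

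The law $d_0$ is the exponential law shifted to the right, and the exponential law is a mixture of $d_0$ and $d_1$. Thus $d_0$ stochastically dominates $d_1$. Given $k$'s claims, the $Y_j$ are therefore independent, and the mean of $Y_j$ is a nonincreasing function of $C_{kj}$ alone.

Let $Y_j^*$ be fresh independent variables with the same marginal laws as the $Y_j$, and let $\varphi(z)=(1-z)^+$. Replace $Y_l$ by $Y_l^*$ for $l=n,\dots,1$ in turn. Write $S=\sum_{j<l}w_jY_j$ and $S^*=\sum_{j>l}w_jY_j^*$. The replacement at $l$ lowers the expectation of $\varphi$ by

$$\operatorname{Cov}\big(\Delta(S),Y_l\big),\qquad\text{where }\Delta(z)=\mathbb E\big[\varphi(z+w_l+S^*)-\varphi(z+S^*)\big].$$

By convexity, $\Delta$ is nondecreasing. Given $k$'s claims, $\Delta(S)$ and $Y_l$ are independent. The conditional mean of the first is nonincreasing in $(C_{k1},\dots,C_{k,l-1})$, and that of the second is nonincreasing and affine in $C_{kl}$. By point 3 of Proposition 2.2, the covariance is at most zero.

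Replacing $k$'s clocks by independent exponentials with the same rates therefore does not decrease $\mathbb E[r_i]$.

**Step 2. Replacing all rivals.** Apply Step 1 to each rival in turn. Afterwards, the earliest rival clock on query $j$ is exponential with rate $1-x_{ij}$. These minima are independent of each other and of $i$'s randomness. The wins of $i$ are thus independent given its claims.

If $\theta=0$, then $C=0$ and the winning probability is $x$, as (4) requires. If $\theta>0$, the winning probability given $C=0$ is

$$e^{-(1-x)T}x=x(1-\theta).$$

The unconditional probability is $x$, so the probability given $C=1$ exceeds this by $x\theta/c=\mu/p$. ∎

### Proof of Proposition 3.1

Use Proposition 2.3 and condition on the claims.

Let $\varphi$ be convex on $[0,\infty)$ with $\varphi(0)=0$. Such a function is superadditive, so for nonnegative integers $a$ and $a'$,

$$\varphi(a+a'/2)\ge a\,\varphi(1)+a'\varphi(1/2).\tag{A2}$$

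For $p\in[0,1]$, convexity also gives

$$\varphi(p)\le p\,\varphi(1),\qquad \varphi(p)\le(2p-1)^+\varphi(1)+2\min\{p,1-p\}\,\varphi(1/2).\tag{A3}$$

For a heavy query, let $V$ be Bernoulli with mean $\tau$. Then $\mathbb E\varphi(pW)=x\varphi(p)\le\mathbb E\varphi(V)$.

For a light query, put $\omega=x(1-\theta)$ and let $V=A+A'+A''/2$, with independent

$$A\sim\text{Bernoulli}(C\mu),\quad A'\sim\text{Poisson}\big(\omega(2p-1)^+\big),\quad A''\sim\text{Poisson}\big(2\omega\min\{p,1-p\}\big).$$

By (4), $\mathbb E\varphi(pW)=(C\mu/p)\varphi(p)+\omega\varphi(p)$. Apply the two inequalities of (A3) to these two terms respectively, and then apply (A2). This gives $\mathbb E\varphi(pW)\le\mathbb E\varphi(V)$.

Now replace each $p_jW_j$ by an independent $V_j$, one at a time. At each step use $\varphi(z)=(1-S-z)^+-(1-S)^+$, conditioning on the sum $S$ of the other terms. We obtain $\mathbb E[r]\le\mathbb E(1-\sum_jV_j)^+$.

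The sum $\sum_jV_j$ consists of jumps of size $1$ and jumps of size $1/2$, which are independent given the claims. Since $(2p-1)^++\min\{p,1-p\}=p$, the variables $A'$ have total mean $M-D$. The conditional probability of no unit jump is therefore

$$\prod_{j\text{ heavy}}(1-\tau_j)\,(1-\mu)^{N_n}\,e^{-(M-D)}.$$

The number of half jumps is Poisson with mean $2D$. In the absence of unit jumps, the unspent fraction is $1$ with no half jump, $1/2$ with one, and $0$ otherwise. Its mean is $e^{-2D}(1+D)$. Multiplying the two expressions and averaging over the claims proves (5). ∎

### Proof of Proposition 3.2

If some $\tau_j=1$, then (5) gives $\mathbb E[r]=0$, so assume otherwise. Fix $\kappa\in[0,0.22]$. It suffices to show

$$\mathbb E[r]\le\exp\big(h(\kappa)-(1+\kappa)t\big),\tag{A4}$$

because the minimum of the right side over $\kappa$ is $f(t)$.

**Step 1. Exponential bounds on the factors.** We use the tangent inequality $\ln z\le\lambda z-1-\ln\lambda$, valid for $z,\lambda>0$. Taking $z=1+D$ and $\lambda=1-\kappa$ gives

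$$(1+D)e^{-D}\le\exp\big(-\kappa D-\kappa-\ln(1-\kappa)\big).$$

Next, let $a=\frac54\kappa\le0.275$. By point 2 of Proposition 2.2,

$$\mathbb E\big[(1-\mu)^{N_n}\big]=(1-\mu)^{\lfloor s_n\rfloor}(1-\mu\rho_n).$$

We have $1-\mu\le e^{-(1+a)\mu}$, since $(1+a)\mu\le0.51<\ln(5/3)$. The tangent inequality with $z=1-\mu\rho_n$ and $\lambda=1+a$ then yields

$$\mathbb E\big[(1-\mu)^{N_n}\big]\le\exp\big(-(1+a)\mu s_n+a-\ln(1+a)\big).$$

The constants in these two bounds sum to $h(\kappa)$, and $\mu s_n=\sum_j\tau_j\theta_j$. Substituting into (5) gives $\mathbb E[r]\le\exp(h(\kappa)-\sum_j\gamma_j)$, where

$$\gamma_j=\begin{cases}-\ln(1-\tau_j),&j\text{ heavy},\\ \tau_j(1+\kappa J_j),&j\text{ light},\end{cases}\qquad J_j=\tfrac54\theta_j+(1-\theta_j)\min\Big\{1,\frac1{p_j}-1\Big\}.$$

Queries with $\tau_j=0$ are omitted. To prove (A4), we show that every query satisfies

$$\gamma\ge(1+\kappa)\,\ell(\tau).\tag{A5}$$

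Both sides are affine in $\kappa$, and (A5) holds at $\kappa=0$ because $\ell(\tau)\le\tau$. We may therefore take $\kappa=0.22$.

**Step 2. Heavy queries.** The ratio $-\ln(1-\tau)/\tau$ increases in $\tau$, while $\ell(\tau)/\tau$ decreases. At $\tau=1/4$,

$$4\ln(4/3)>1.15>1.22\times5\ln(6/5).$$

Hence (A5) holds for $\tau>1/4$.

**Step 3. Light queries.** Step 4 will show that

$$J\ge1-1.92\,\tau.\tag{A6}$$

This implies $\gamma\ge\tau(1.22-0.4224\,\tau)$. On the other side, apply $\ln(1+z)\le z-z^2/2+z^3/3$ with $z=\frac45\tau\le\frac15$:

$$1.22\,\ell(\tau)\le1.22\,\tau\big(1-\tfrac{26}{75}\tau\big)\le\tau(1.22-0.4229\,\tau).$$

So (A5) follows from (A6).

**Step 4. Proof of (A6).** If $p\le1/2$, then $J\ge1$. Fix $p>1/2$, and define

$$L(u)=\int_0^1u^z\,dz,\qquad 0<u\le1 .$$

For $u<1$ this equals $(1-u)/(-\ln u)=1/m(1-u)$. The function $L$ is an increasing concave bijection of $(0,1]$, so its inverse is increasing and convex.

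For $0\le\tau\le p-\mu$, set

$$u(\tau)=L^{-1}\Big(\frac{\mu}{p-\tau}\Big),\qquad J(\tau)=\frac54-u(\tau)\Big(\frac94-\frac1p\Big).$$

On light queries in this range, (2) gives $u=1-\theta$, so $J(\tau)$ agrees with the earlier definition of $J$. The function $u$ is convex and $9/4-1/p>0$, so $J(\tau)$ is concave.

For $\tau\ge p-\mu$ we have $\theta=0$, so $J$ stays constant while the right side of (A6) decreases. It therefore suffices to check (A6) at $\tau=p-\mu$ and at $\tau=0$.

At $\tau=p-\mu$ we have $J=1/p-1$, and (A6) reads $1/p+1.92\,p\ge2.768$. This holds because $1/p+1.92\,p\ge2\sqrt{1.92}>2.77$.

At $\tau=0$ we have $1/p=\frac52L(u)$, and (A6) reads

$$10\,u\,L(u)\ge9u-1.\tag{A7}$$

Write $u=v^3$ with $0<v<1$. We use Karamata's classical bound $L(v^3)\ge(v+v^3)/(1+v)$. To verify it, note that

$$\frac{(1-v^3)(1+v)}{v+v^3}+3\ln v$$

vanishes at $v=1$ and has derivative $-(1-v)^3(1-v^3)/(v+v^3)^2\le0$. It is therefore nonnegative on $(0,1]$, which is the stated bound.

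With this bound, (A7) reduces to

$$q(v):=10v^3+v+v^{-2}+v^{-3}\ge9 .$$

The function $q$ is convex, with $q(0.72)>9.06$ and $0<q'(0.72)<0.031$. Its tangent at $0.72$ gives $q(v)>9.06-0.031>9$ on $(0,1]$. This proves (A6), and hence (A5) and (A4). ∎

### Proof of Proposition 3.3

Let $t_{ij}$ be the level of advertiser $i$ after query $j$, with $t_{i0}=0$ and $t_i=t_{in}$. Define

$$\alpha_i=B_i\big(\Gamma-R(t_i)\big),\qquad \beta_j=\max_i\,b_{ij}R(t_{ij}).$$

Both are nonnegative by Proposition 2.1.

**Step 1. Bounding the benchmark.** Since $R$ is decreasing, $\beta_j\ge b_{ij}R(t_i)$. Hence $p_{ij}\alpha_i+\beta_j\ge\Gamma b_{ij}$ for all $i$ and $j$. For any feasible $z$,

$$\Gamma\sum_{i,j}b_{ij}z_{ij}\le\sum_i\alpha_i\sum_jp_{ij}z_{ij}+\sum_j\beta_j\sum_iz_{ij}\le\sum_i\alpha_i+\sum_j\beta_j .$$

**Step 2. Bounding revenue.** Because $e^{4t/5}R(t)$ is nonincreasing,

$$\int_{t_{i,j-1}}^{t_{ij}}R(z)\,dz\ \ge\ R(t_{ij})\int_0^{\ell(\tau_{ij})}e^{4z/5}\,dz\ =\ \tau_{ij}R(t_{ij}).$$

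The identities $f=R+H$, $H'=-R$ and $f(0)=1$ give $1-f(t)=\Gamma-R(t)+\int_0^tR$. By Proposition 3.2,

$$\mathbb E[\mathrm{ALG}]\ \ge\ \sum_iB_i\big(1-f(t_i)\big)\ \ge\ \sum_i\alpha_i+\sum_j\sum_ix_{ij}\,b_{ij}R(t_{ij}).$$

The shares of query $j$ sum to one, and by (1) every advertiser with a positive share attains $\beta_j$. The last inner sum therefore equals $\beta_j$. Together with Step 1, this gives $\mathbb E[\mathrm{ALG}]\ge\Gamma\cdot\mathrm{LP}$, and $\Gamma>0.53$ by Proposition 2.1. ∎
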